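\documentclass[10pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage[a4paper,margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\allowdisplaybreaks

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\pt}{\partial_t}
\newcommand{\px}{\partial_x}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\wet}{\mathbf 1_{\{\rho_\eps>0\}}}
\newcommand{\wstar}{\overset{\ast}{\rightharpoonup}}
\newcommand{\step}[2]{\par\medskip\noindent\underline{Step #1.} \emph{#2.}}

\begin{document}

\title[Large-data relaxation limit for the Euler equations]{Zero relaxation limit for large solutions of the isentropic Euler equations via compensated compactness}
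\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the isentropic Euler equations with a stiff source that drives the velocity to a function $V(\rho)$ of the density. Examples are the Saint-Venant equations for flow down an incline and Payne--Whitham traffic models. We prove that Whitham's subcharacteristic condition implies the zero relaxation limit for all entropy solutions with values in the natural invariant region. The solutions may have large amplitude, contain vacuum, and start far from equilibrium. Their limits are weak solutions of $\partial_t\rho+\partial_x(\rho V(\rho))=0$. If this flux is strictly convex or concave, the whole family converges strongly to the entropy solution. The classical theorem of Chen, Levermore, and Liu applies near equilibrium, where their entropy is known to be dissipated. We construct convex entropies that are dissipated in the entire invariant region, by solving a system of Abel--Volterra equations, and conclude by compensated compactness. For the Saint-Venant equations with Ch\'ezy friction the answer is sharp: the kinematic wave approximation is valid for all uniformly bounded families of entropy solutions if and only if the Froude number is at most $2$.
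\end{abstract}

\maketitle

\section{Introduction}

\subsection{Euler equations with relaxation}

\textit{Hyperbolic systems with relaxation} describe media in which some quantities are conserved while others are pushed rapidly toward an equilibrium. They are used for rivers, highway traffic, and gases with internal degrees of freedom (see, e.\,g., \cite{Whi74}).

We consider the \textit{isentropic Euler equations} with a stiff source, in $\Omega\coloneqq\,]0,+\infty[\,\times\R$:
\begin{align}\label{eq:euler}
\begin{cases}
\pt\rho_\eps+\px(\rho_\eps u_\eps)=0,\\
\pt(\rho_\eps u_\eps)+\px\big(\rho_\eps u_\eps^2+P(\rho_\eps)\big)=\eps^{-1}S(\rho_\eps,u_\eps).
\end{cases}
\end{align}
Here $\rho_\eps\ge0$ is the density, $u_\eps$ the velocity, $m_\eps\coloneqq\rho_\eps u_\eps$ the momentum, and $\eps>0$ the \textit{relaxation time}, which runs through a sequence tending to zero. The \textit{pressure} and the \textit{sound speed} are
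\[
P(\rho)\coloneqq\frac{\theta^2}{\gamma}\rho^\gamma,\qquad c(\rho)\coloneqq\theta\rho^\theta,\qquad\text{where }\gamma>1,\quad\theta\coloneqq\frac{\gamma-1}{2}.
\]
Any other constant in front of $\rho^\gamma$ can be absorbed by rescaling $\rho$.

We fix a density $\bar\rho>0$, which need not be small. The \textit{source} $S$ relaxes the velocity to an \textit{equilibrium velocity} $V(\rho)$:
\begin{align}\label{ass:S}
S\in \mathrm C(]0,\bar\rho]\times\R),\qquad (u-V(\rho))\,S(\rho,u)<0\quad\text{whenever }u\ne V(\rho).
\end{align}
The function $V$ is smooth, but may behave like a power at vacuum:
\begin{align}\label{ass:V}
V\in \mathrm C([0,\bar\rho])\cap \mathrm C^\infty(]0,\bar\rho]),\qquad|\rho^jV^{(j)}(\rho)|\le C_j\,\rho^\theta\quad\text{for all }j\ge1.
\end{align}
The essential hypothesis is Whitham's \textit{subcharacteristic condition}: for some $0<\alpha<1$,
\begin{align}\label{ass:sub}
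\rho\,|V'(\rho)|\le\alpha\,c(\rho)\qquad\text{for }0<\rho\le\bar\rho.
\end{align}
The main examples are the following.
\begin{enumerate}[(a)]
\item The \textit{Saint-Venant equations with Ch\'ezy friction}. Here $\rho$ is proportional to the depth, $F>0$ is the \textit{Froude number} of the uniform flows, and
\begin{align}\label{eq:chezy}
\gamma=2,\qquad S(\rho,u)=\rho-\frac{4}{F^2}\,u|u|,\qquad V(\rho)=\frac F2\sqrt\rho.
\end{align}
Condition \eqref{ass:sub} holds, for every $\bar\rho$, exactly when $F<2$.
\item The same equations with \textit{Manning friction}: $S=\rho-\kappa^{-2}\rho^{-1/3}u|u|$ and $V=\kappa\rho^{2/3}$. Condition \eqref{ass:sub} reads $V(\bar\rho)/c(\bar\rho)<3/2$.
\item \textit{Payne--Whitham traffic models} with $1<\gamma\le3$, $S=\rho(V(\rho)-u)$, and $V$ affine and decreasing. Condition \eqref{ass:sub} reads $\bar\rho\,|V'|<c(\bar\rho)$.
\end{enumerate}

The natural state space is the \textit{invariant region}
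\begin{align}\label{eq:Sigma}
\Sigma\coloneqq\big\{(\rho,u):\ \rho\ge0,\ \ \rho^\theta+|u-V(\bar\rho)|\le\bar\rho^{\,\theta}\big\}.
\end{align}
It is bounded by level sets of the Riemann invariants $u\pm\rho^\theta$, and \eqref{ass:S} and \eqref{ass:sub} make the source point inward along its sides. It contains vacuum states and all equilibria with $\rho\le\bar\rho$. In example (a) with $F<2$, any bounded set of states lies in $\Sigma$ once $\bar\rho$ is large enough.

To define solutions, we recall the \textit{weak entropy pairs} of gas dynamics \cite{DiP83,LPT94}. For $g\in\mathrm C^2(\R)$, they are
\begin{align}\label{eq:weak-entropy}
E^g\coloneqq\rho\int g(u+\rho^\theta z)\dd\omega(z),\qquad
Q^g\coloneqq\rho\int(u+\theta\rho^\theta z)\,g(u+\rho^\theta z)\dd\omega(z),
\end{align}
where $\omega$ is the probability measure on $[-1,1]$ given by
\[
\mathrm d\omega(z)\coloneqq c_\lambda(1-z^2)^\lambda\dd z,\qquad\lambda\coloneqq\frac{1-\theta}{2\theta}>-\frac12.
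\]
If $g$ is convex, then $E^g$ is a convex function of $(\rho,m)$. We call a bounded pair $(\rho_\eps,u_\eps)$, with $\rho_\eps\ge 0$, an \textit{admissible solution} with initial density $\rho_{0,\eps}$ if the following two conditions hold. First, the mass equation holds in the sense of distributions, with datum $\rho_{0,\eps}$. Second,
\begin{align}\label{eq:admissible}
\pt E^g(\rho_\eps,u_\eps)+\px Q^g(\rho_\eps,u_\eps)\le\frac1\eps\,(S\,\partial_mE^g)(\rho_\eps,u_\eps)\,\wet\qquad\text{in }\mathcal D'(\Omega),
\end{align}
with a locally integrable right-hand side, for all convex $g\in\mathrm C^2(\R)$ with $g'(V(0))=0$. Entropy solutions in the usual sense of \cite{LPT94} are admissible. The momentum equation will be used only through \eqref{eq:admissible}, so the friction at dry points need not be specified.

\begin{remark}[Existence]\label{rk:existence}
Suppose that $S$ is continuous up to $\rho=0$ and locally Lipschitz for $\rho>0$, as in (a) and (c). For data in $\Sigma$, admissible solutions with values in $\Sigma$ are then provided by the classical vanishing viscosity method. Indeed, $\Sigma$ is invariant for the parabolic system \cite{CCS77}, and a bounded source does not affect the compactness theorems of \cite{DiP83,LPT94,LPS96}. Inequality \eqref{eq:admissible} passes to the limit because $g'(u)S(0,u)\le0$. Our results do not depend on how the solutions are obtained.
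\end{remark}

\subsection{Zero relaxation limit problem}

As $\eps\searrow0$, one expects that $u_\eps-V(\rho_\eps)$ vanishes and that $\rho_\eps$ converges to the entropy solution \cite{Kru70} of the \textit{kinematic wave equation}
\begin{align}\label{eq:limit}
\begin{cases}
\pt\rho+\px f(\rho)=0,&(t,x)\in\Omega,\\
\rho(0,x)=\rho_0(x),&x\in\R,
\end{cases}
\qquad\text{where } f(\rho)\coloneqq\rho V(\rho).
\end{align}
By \eqref{ass:V}, $f\in\mathrm C^1([0,\bar\rho])$. This approximation was introduced by Lighthill and Whitham to describe floods in long rivers \cite{LW55}. Condition \eqref{ass:sub} says that $f'$ lies strictly between the characteristic speeds $V\pm c$ of \eqref{eq:euler}; it comes from the linear stability analysis of uniform flows \cite{Whi74}. In example (a), the threshold $F=2$ goes back to Jeffreys \cite{Jef25}, and above it there are the \textit{roll waves} of Dressler \cite{Dre49}. The problem is whether this linear condition suffices for the nonlinear limit when the solutions are large and contain shocks.

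The nonlinear theory began with Liu \cite{Liu87}. Smooth solutions are covered by the theory of Yong \cite{Yon99}. For weak solutions, the closest results to ours are those of Chen and Liu \cite{CL93} and of Chen, Levermore, and Liu \cite{CLL94}, who brought compensated compactness to relaxation problems. In \cite{CLL94}, an entropy of \eqref{eq:limit} is extended to an entropy of a general $2\times2$ system by solving a Cauchy problem from the equilibrium curve. The extension is shown to be convex and dissipated in a neighborhood of that curve, and the convergence theorem requires the solutions to stay there. In practice, this is a smallness condition. The method was developed further by Lattanzio and Marcati \cite{LM97,LM99}.

Results without smallness have relied on additional structure: a linear principal part \cite{Nat96,Ser00}, or total variation estimates that are specific to the isothermal pressure law \cite{LNY00,AG01} or to Temple systems \cite{GL19}. For the Saint-Venant equations, large hydraulic shock profiles have been studied under small perturbations \cite{YZ20}. To our knowledge, the limit of \eqref{eq:euler} for general large solutions has remained open, even in example (a).

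\subsection{Main results}

Our strategy resembles that of Coclite, De Nitti, and Huang \cite{CDH25} for the local limit of nonlocal traffic models. For the exponential kernel, their problem is itself a relaxation limit \cite{BS20}. They dispense with total variation bounds by finding an entropy balance whose remainder has a sign for \emph{all} states, including those near vacuum, where it degenerates. The integrated remainder then gives
\begin{align}\label{eq:goal}
\{\pt\eta(\rho_\eps)+\px q(\rho_\eps)\}_{\eps}\ \text{ is precompact in }\mathrm W^{-1,2}_\loc(\Omega)
\end{align}
for all \textit{entropy pairs} $(\eta,q)$ of the limit equation, that is, pairs with $q'=\eta'f'$.

For \eqref{eq:euler}, the difficulty is to find such a balance. The mechanical energy does not provide it, since the source does positive work whenever $u$ lies between $0$ and $V(\rho)$. Our first theorem shows that the subcharacteristic condition always does.

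\begin{theorem}[Global dissipation and compactness of the entropy production]\label{th:main}
Let us assume \eqref{ass:S}--\eqref{ass:sub}.
\begin{enumerate}[(i)]
\item There is a convex function $g_0\in\mathrm C^2(\R)$, with $g_0'(V(0))=0$, such that
\[
S\,\partial_mE^{g_0}<0\qquad\text{at every point of $\Sigma$ with $\rho>0$ and $u\ne V(\rho)$.}
\]
The restriction of $E^{g_0}$ to the curve $u=V(\rho)$ is a strictly convex function of $\rho\in[0,\bar\rho]$.
\item If $(\rho_\eps,u_\eps)$ are admissible solutions with values in $\Sigma$, then $m_\eps-f(\rho_\eps)\to0$ in $\mathrm L^1_\loc(\Omega)$, and \eqref{eq:goal} holds for every $\eta\in\mathrm C^1([0,\bar\rho])$.
\end{enumerate}
\end{theorem}

The singular limit follows. Since all functions are uniformly bounded, convergence in $\mathrm L^1_\loc(\Omega)$ is equivalent to convergence in $\mathrm L^p_\loc(\overline\Omega)$ for any $1\le p<\infty$.

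\begin{theorem}[Convergence]\label{th:convergence}
Let us assume \eqref{ass:S}--\eqref{ass:sub}. Let $(\rho_\eps,u_\eps)$ be admissible solutions with values in $\Sigma$, and suppose that $\rho_{0,\eps}\wstar\rho_0$ in $\mathrm L^\infty(\R)$.
\begin{enumerate}[(i)]
\item Every weak-$\ast$ limit point of $\{\rho_\eps\}$ is a weak solution of \eqref{eq:limit}. If $f$ is affine on no interval, then $\{\rho_\eps\}$ is precompact in $\mathrm L^1_\loc(\Omega)$.
\item If $f$ is strictly convex or strictly concave, as in (a)--(c), then $(\rho_\eps,m_\eps)\to(\rho,f(\rho))$ in $\mathrm L^1_\loc(\Omega)$, where $\rho$ is the entropy solution of \eqref{eq:limit}.
\end{enumerate}
\end{theorem}

We assume neither smallness, nor bounded variation, nor a lower bound on the density, nor that the initial velocity is close to equilibrium. For the Ch\'ezy law we can also treat the critical Froude number, and this completes the picture.

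\begin{theorem}[Sharp threshold for the Saint-Venant equations]\label{th:SV}
Consider \eqref{eq:euler} with \eqref{eq:chezy}.
\begin{enumerate}[(i)]
\item Let $0<F\le2$. For every uniformly bounded family of admissible solutions with $\rho_{0,\eps}\wstar\rho_0$, we have $(\rho_\eps,m_\eps)\to(\rho,f(\rho))$ in $\mathrm L^1_\loc(\Omega)$, where $\rho$ is the entropy solution of \eqref{eq:limit}.
\item For every $F>2$, there is such a family for which no subsequence of $\{\rho_\eps\}$ converges in $\mathrm L^1_\loc(\Omega)$.
\end{enumerate}
\end{theorem}

Part (ii) is a direct consequence of Dressler's construction. The main new ingredient of the paper is the construction of $g_0$. Its second derivative is comparable to $|\xi-V(0)|^k$ for a large exponent $k$. The use of a large parameter to obtain convex entropies goes back to Lax \cite{Lax71}. Weak entropies generated by powers were used in \cite{HPW11} for linear damping, where $V\equiv0$ and evenness of $g$ suffices for dissipation.

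\subsection{Outline of the paper}
Section \ref{sec:cc} collects the tools from compensated compactness. In Section \ref{sec:entropy}, we reduce the sign of the entropy production to two integral equations for $g''$. We solve them in Section \ref{sec:construction}, which proves Theorem \ref{th:main}(i), and we prove Theorem \ref{th:main}(ii) in Section \ref{sec:production}. Theorems \ref{th:convergence} and \ref{th:SV} are deduced in Section \ref{sec:proof}. Section \ref{sec:conclusion} lists the questions left open.

\section{Compensated compactness}\label{sec:cc}

Throughout this section, $f\in\mathrm C^1([0,\bar\rho])$ and $0\le\rho_\eps\le\bar\rho$. Along a subsequence, $\rho_\eps$ generates a \textit{Young measure} $\nu_{t,x}$: for every continuous $h$, we have $h(\rho_\eps)\wstar\langle\nu_{t,x},h\rangle$. The subsequence converges in $\mathrm L^1_\loc$ exactly when $\nu_{t,x}$ is a Dirac mass almost everywhere.

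We will verify \eqref{eq:goal} with the following form of Murat's lemma \cite{Mur81} (see also \cite[Chapter 17]{Daf16}).

\begin{lemma}[Murat's lemma]\label{lm:Murat}
A sequence of non-positive distributions that is bounded in $\mathrm W^{-1,\infty}_\loc(\Omega)$ is precompact in $\mathrm W^{-1,2}_\loc(\Omega)$.
\end{lemma}

The next result is Tartar's theorem \cite{Tar79}, in the version of Chen and Lu \cite{CL89}.

\begin{proposition}[Compensated compactness]\label{prop:cc}
Suppose that $\rho_\eps\wstar\rho$ and that \eqref{eq:goal} holds for $\eta=\mathrm{id}$ and for $\eta=f$. Then $f(\rho_\eps)\wstar f(\rho)$. If $f$ is affine on no interval, then $\rho_\eps\to\rho$ in $\mathrm L^1_\loc(\Omega)$.
\end{proposition}

\begin{proof}
The div--curl lemma, applied to these two entropy pairs, gives
\[
\iint\Big[(a-b)\int_b^af'(s)^2\dd s-\big(f(a)-f(b)\big)^2\Big]\dd\nu_{t,x}(a)\dd\nu_{t,x}(b)=0\qquad\text{for a.\,e. }(t,x).
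\]
By the equality case of the Cauchy--Schwarz inequality, $f$ is affine on the convex hull of the support of $\nu_{t,x}$. Both claims follow.
\end{proof}

We will not obtain the entropy inequalities of \eqref{eq:limit} for all convex entropies. For convex fluxes, however, one of them is enough, as shown by Panov \cite{Pan94} and by De Lellis, Otto, and Westdickenberg \cite{DOW04}. We need a version for approximate solutions, with an initial layer and an entropy that degenerates at $\rho=0$. We therefore include the proof, which follows the argument of \cite{DOW04}.

\begin{proposition}[A single entropy]\label{prop:one}
Let $f$ be strictly convex or strictly concave, let $\eta\in\mathrm C^1([0,\bar\rho])$ be strictly convex, and let $q'=\eta'f'$. Let $m_\eps,E_\eps,Q_\eps$ be uniformly bounded functions such that
\[
\pt\rho_\eps+\px m_\eps=0,\qquad\rho_\eps(0,\cdot)\wstar\rho_0,\qquad\pt E_\eps+\px Q_\eps\le\sigma_\eps\quad\text{in }\mathcal D'(\Omega).
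\]
Suppose that $m_\eps-f(\rho_\eps)$, $E_\eps-\eta(\rho_\eps)$, $Q_\eps-q(\rho_\eps)$, and $\sigma_\eps$ tend to zero in $\mathrm L^1_\loc(\Omega)$. Then $\rho_\eps$ converges in $\mathrm L^1_\loc(\Omega)$ to the entropy solution of \eqref{eq:limit}.
\end{proposition}

\begin{proof}
Replacing $x$ by $-x$ if needed, we assume that $f$ is convex. We extend it to a convex $\mathrm C^1$ function on $\R$.

\step{1}{Potentials} Let $U_\eps$ be the Lipschitz function with $\px U_\eps=\rho_\eps$, $\pt U_\eps=-m_\eps$, and $U_\eps(0,0)=0$. Along a subsequence, $U_\eps\to U$ locally uniformly, where
\begin{align}\label{eq:U}
\px U=\langle\nu_{t,x},\mathrm{id}\rangle,\qquad\pt U=-\langle\nu_{t,x},f\rangle,\qquad U(0,x)=\int_0^x\rho_0(y)\dd y.
\end{align}
We show that $U$ is a viscosity solution of $\pt U+f(\px U)=0$. Let $\Phi\in\mathrm C^1$ be such that $U-\Phi$ has a strict local extremum, equal to zero, at a point of $\Omega$. Let $(\tau,\zeta)$ be the value of $(\pt\Phi,\px\Phi)$ at that point.

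\step{2}{The subsolution inequality} Let $B_\ell$ be the ball of small radius $\ell$ around the point, and let $2\delta\coloneqq\min_{\partial B_\ell}|U-\Phi|>0$. Set $\chi(y)\coloneqq(\delta-y)_+^2$ for a minimum and $\chi(y)\coloneqq(\delta+y)_+^2$ for a maximum. With $w\coloneqq|\chi'(U-\Phi)|$, define the probability measure
\[
\mu_\ell\coloneqq\Big(\int_{B_\ell}w\Big)^{-1}\int_{B_\ell}w(t,x)\,\nu_{t,x}\dd t\dd x.
\]
The function $\chi(U-\Phi)$ vanishes near $\partial B_\ell$, so $\int_{B_\ell}w\,\nabla(U-\Phi)=0$. Let $\mu$ be a limit point of $\mu_\ell$ as $\ell\searrow0$. By \eqref{eq:U},
\begin{align}\label{eq:moments}
\langle\mu,\mathrm{id}\rangle=\zeta,\qquad\langle\mu,f\rangle=-\tau.
\end{align}
Jensen's inequality gives $\tau+f(\zeta)\le0$.

\step{3}{The supersolution inequality} Suppose that the extremum is a minimum. For small $\eps$, the function $\chi(U_\eps-\Phi)\mathbf 1_{B_\ell}$ is non-negative, Lipschitz, and compactly supported in $B_\ell$. Using it as a test function in the entropy inequality, we find
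\[
\int_{B_\ell}|\chi'(U_\eps-\Phi)|\,\big[E_\eps\,(m_\eps+\pt\Phi)-Q_\eps\,(\rho_\eps-\px\Phi)\big]\ge-\int_{B_\ell}\sigma_\eps\,\chi(U_\eps-\Phi).
\]
We let $\eps\searrow0$, divide by $\int_{B_\ell}w$, and let $\ell\searrow0$. This gives $\langle\mu,\eta\,(f+\tau)-q\,(\mathrm{id}-\zeta)\rangle\ge0$. By \eqref{eq:moments}, the last inequality is equivalent to
\[
\iint\Big[(a-b)\big(q(a)-q(b)\big)-\big(\eta(a)-\eta(b)\big)\big(f(a)-f(b)\big)\Big]\dd\mu(a)\dd\mu(b)\le0.
\]
The integrand equals $\frac12\int_b^a\int_b^a(\eta'(s)-\eta'(s'))(f'(s)-f'(s'))\dd s\dd s'$, which is positive for $a\ne b$. Hence $\mu$ is a Dirac mass, and $\tau+f(\zeta)=0$.

\step{4}{Conclusion} The Lipschitz viscosity solution with the datum in \eqref{eq:U} is unique \cite{Ish84}, and its $x$-derivative is the entropy solution of \eqref{eq:limit} (see, e.\,g., \cite{KR02}). Since $U$ solves the equation almost everywhere, $\langle\nu_{t,x},f\rangle=f(\langle\nu_{t,x},\mathrm{id}\rangle)$. By strict convexity, $\nu_{t,x}$ is a Dirac mass. The limit does not depend on the subsequence, so the whole family converges.
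\end{proof}

\section{Entropy balance}\label{sec:entropy}

From now on we use the notation
\[
r\coloneqq\rho^\theta,\qquad R\coloneqq\bar\rho^{\,\theta},\qquad v(r)\coloneqq V(\rho),\qquad I\coloneqq[v(R)-R,\,v(R)+R].
\]
Since $v'(r)=\rho V'(\rho)/c(\rho)$, assumptions \eqref{ass:V} and \eqref{ass:sub} become
\begin{align}\label{eq:v}
|v'|\le\alpha<1,\qquad(r\partial_r)^jv'\ \text{ is bounded on $]0,R]$ for every }j\ge0.
\end{align}
A state belongs to $\Sigma$ exactly when $[u-r,u+r]\subset I$. Differentiating \eqref{eq:weak-entropy}, we get
\begin{align}\label{eq:Em}
\partial_mE^g=\int g'(u+rz)\dd\omega(z).
\end{align}
This is the average of $g'$ against a positive kernel. If $g$ is convex, it is non-decreasing in $u$. Thus the remainder in \eqref{eq:admissible} has a sign in all of $\Sigma$ as soon as \eqref{eq:Em} vanishes on the equilibrium curve.

Given $\phi\in\mathrm C(]0,R])$, we say that $g\in\mathrm C^2(\R)$ is \textit{compatible, with profile} $\phi$, if $g'(v(0))=0$ and, for both choices of sign,
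\begin{align}\label{eq:compatible}
\int(1\pm z)\,g''(v(r)+rz)\dd\omega(z)=(1\mp v'(r))\,\phi(r),\qquad0<r\le R.
\end{align}
Compatible functions form a linear space. We denote the \textit{traces} of a weak entropy pair on the equilibrium curve by
\[
\eta^g(\rho)\coloneqq E^g(\rho,V(\rho)),\qquad q^g(\rho)\coloneqq Q^g(\rho,V(\rho)).
\]

\begin{proposition}[Entropy balance]\label{prop:balance}
Let us assume \eqref{ass:S}--\eqref{ass:sub}, and let $g$ be compatible, with profile $\phi$. Then $\eta^g,q^g\in\mathrm C^1([0,\bar\rho])$ and
\begin{align}\label{eq:trace}
(q^g)'=(\eta^g)'f',\qquad(\eta^g)''(\rho)=\frac{c(\rho)^2}{\rho}\,\big(1-v'(r)^2\big)\,\phi(r)\quad\text{for }\rho>0.
\end{align}
If $g$ is convex, then $S\,\partial_mE^g\le0$ in $\Sigma\cap\{\rho>0\}$, so that admissible solutions with values in $\Sigma$ satisfy
\begin{align}\label{eq:balance}
\pt E^g(\rho_\eps,u_\eps)+\px Q^g(\rho_\eps,u_\eps)\le-\frac1\eps\,\big|S\,\partial_mE^g\big|(\rho_\eps,u_\eps)\,\wet.
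\end{align}
If also $g''>0$ a.\,e.\ in $I$, then $S\,\partial_mE^g<0$ at the points of $\Sigma\cap\{\rho>0\}$ with $u\ne V(\rho)$.
\end{proposition}

\begin{proof}
In the integrals below, $g$ and its derivatives are evaluated at $v(r)+rz$.

\step{1}{Sign of the remainder} Adding and subtracting the two equations in \eqref{eq:compatible}, we obtain
\begin{align}\label{eq:two-moments}
\int g''\dd\omega=\phi,\qquad\int z\,g''\dd\omega=-v'\phi.
\end{align}
Hence $\frac{\mathrm d}{\mathrm dr}\int g'\dd\omega=\int(v'+z)\,g''\dd\omega=0$. Since $\int g'\dd\omega\to g'(v(0))=0$ as $r\searrow0$, we conclude that
\begin{align}\label{eq:Em-zero}
\partial_mE^g=0\qquad\text{on the curve }u=V(\rho).
\end{align}
If $g$ is convex, \eqref{eq:Em} and \eqref{eq:Em-zero} give $(u-V(\rho))\,\partial_mE^g\ge0$. If $g'$ is strictly increasing in $I$, this inequality is strict in $\Sigma$ for $u\ne V(\rho)$. The claims about signs now follow from \eqref{ass:S}.

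\step{2}{Traces} Regard $E^g$ and $Q^g$ as functions of $(\rho,m)$. Then $\nabla Q^g$ is the product of $\nabla E^g$ with the Jacobian matrix of the flux in \eqref{eq:euler}, whose first row is $(0,1)$. By \eqref{eq:Em-zero}, on the equilibrium curve we have $\nabla Q^g=(0,\partial_\rho E^g)$ and $(\eta^g)'=\partial_\rho E^g$. This gives $(q^g)'=(\eta^g)'f'$. Explicitly,
\[
(\eta^g)'=\int\big(g+\theta rz\,g'\big)\dd\omega,
\]
which is continuous up to $\rho=0$. Using $\int g'\dd\omega=0$ again,
\[
\frac{\mathrm d}{\mathrm dr}(\eta^g)'=(1+\theta)\int z\,g'\dd\omega+\theta r\int z(v'+z)\,g''\dd\omega.
\]
Since $2(\lambda+1)=(1+\theta)/\theta$, an integration by parts shows that the first term equals $\theta r\int(1-z^2)\,g''\dd\omega$. By \eqref{eq:two-moments},
\[
\frac{\mathrm d}{\mathrm dr}(\eta^g)'=\theta r\int(1+v'z)\,g''\dd\omega=\theta r\,(1-v'^2)\,\phi.
\]
Multiplying by $\mathrm dr/\mathrm d\rho=\theta r/\rho$ yields \eqref{eq:trace}.
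\end{proof}

\begin{remark}[Role of the subcharacteristic condition]
If $g''>0$ a.\,e.\ and \eqref{eq:Em-zero} holds, then $\int(v'+z)\,g''\dd\omega=0$, which forces $|v'|<1$. For the Ch\'ezy law, $v(r)=Fr/2$, and one can satisfy \eqref{eq:Em-zero} explicitly:
\[
g(\xi)=A\,\xi_+^3+\xi_-^3,\qquad A\coloneqq\frac{\int(F/2+z)_-^2\dd\omega}{\int(F/2+z)_+^2\dd\omega},
\]
where $\xi_\pm\coloneqq\max\{\pm\xi,0\}$. The constant $A$ is positive exactly when $F<2$.
\end{remark}

\section{Proof of Theorem \ref{th:main}(i)}\label{sec:construction}

We now solve \eqref{eq:compatible}. As $r$ grows, the interval $[v(r)-r,v(r)+r]$ expands at \emph{both} ends, because $|v'|<1$. For this reason \eqref{eq:compatible} is a system of Volterra type for the values of $g''$ on the two sides of $v(0)$. Each equation is dominated by one of the two ends.

\begin{lemma}[Solution of the compatibility equations]\label{lm:volterra}
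Let us assume \eqref{eq:v}. There is $k\ge1$ with the following properties.
\begin{enumerate}[(a)]
\item Let $\phi\in\mathrm C^\infty(]0,R])$ satisfy $|(r\partial_r)^j\phi|\le C_jr^k$ for all $j\ge0$. Then there is a compatible function $g$, with profile $\phi$, such that $|g''(\xi)|\le C|\xi-v(0)|^k$ in $I$ and $g''$ is constant on each side of $I$.
\item For $\phi(r)=r^k$, this function also satisfies $g''(\xi)\ge C^{-1}|\xi-v(0)|^k$ in $I$.
\end{enumerate}
\end{lemma}

\begin{proof}
After a translation in $\xi$, we may assume that $v(0)=0$. It suffices to find $\psi=g''\in\mathrm C(I)$: we then extend it by constants and integrate twice from $0$.

\step{1}{An Abel--Volterra system} Set $a(r)\coloneqq r+v(r)$ and $b(r)\coloneqq r-v(r)$. Then $a',b'\in[1-\alpha,1+\alpha]$ and $I=[-b(R),a(R)]$. We use the logarithmic variables
\[
r=e^y,\qquad s=e^{y'},\qquad\tau=y-y'\ge0,\qquad y\le Y\coloneqq\log R,
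\]
and we take as the unknown the vector $\Psi(y')\coloneqq\big(\psi(a(s)),\,\psi(-b(s))\big)$. Let
\[
A_1\coloneqq\frac{a(r)-a(s)}{r\tau},\quad A_2\coloneqq\frac{a(s)+b(r)}{r},\quad B_1\coloneqq\frac{b(r)-b(s)}{r\tau},\quad B_2\coloneqq\frac{a(r)+b(s)}{r}.
\]
We split the integrals in \eqref{eq:compatible} according to the sign of $\xi=v(r)+rz$.
\begin{itemize}
\item For $\xi=a(s)$, we have $1-z=\tau A_1$, $1+z=A_2$, and $|\mathrm dz|=a'(s)e^{-\tau}\dd y'$.
\item For $\xi=-b(s)$, we have $1+z=\tau B_1$, $1-z=B_2$, and $|\mathrm dz|=b'(s)e^{-\tau}\dd y'$.
\end{itemize}
Thus \eqref{eq:compatible} takes the form
\begin{align}\label{eq:volterra}
T\Psi(y)\coloneqq\int_{-\infty}^y(y-y')^\lambda\,M(y',y-y')\,\Psi(y')\dd y'=h(y),
\end{align}
where $h(y)\coloneqq\phi(r)\,\big(b'(r),a'(r)\big)$ and
\[
M(y',\tau)\coloneqq c_\lambda e^{-\tau}
\begin{pmatrix}
A_1^\lambda A_2^{\lambda+1}\,a'(s)&\tau B_1^{\lambda+1}B_2^\lambda\,b'(s)\\[2pt]
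\tau A_1^{\lambda+1}A_2^\lambda\,a'(s)&B_1^\lambda B_2^{\lambda+1}\,b'(s)
\end{pmatrix}.
\]

\step{2}{Bounds on the kernel} Since $r=se^\tau$, we can write
\[
A_1=\int_0^1a'(se^{\sigma\tau})\,e^{(\sigma-1)\tau}\dd\sigma,\qquad
A_2=\frac{a(s)}{s}\,e^{-\tau}+\int_0^1b'(\sigma se^\tau)\dd\sigma.
\]
It follows that $(1-\alpha)/(1+\tau)\le A_1\le2$ and $1-\alpha\le A_2\le4$. By \eqref{eq:v}, all the $\tau$-derivatives of $A_1$ and $A_2$ at fixed $s$ are bounded. The same is true of $B_1$ and $B_2$. The $\tau$-derivatives of the powers in $M$ therefore grow at most polynomially, and the factor $e^{-\tau}$ gives
\begin{align}\label{eq:M-bound}
|\partial_\tau^jM(y',\tau)|\le C_j\qquad\text{for }\tau\ge0,\ \ y'+\tau\le Y,\ \ j\ge0.
\end{align}
At $\tau=0$, the matrix is diagonal. More precisely,
\begin{align}\label{eq:D}
D(y)\coloneqq\Gamma(\lambda+1)\,M(y,0)=2^{\lambda+1}c_\lambda\Gamma(\lambda+1)\operatorname{diag}\big(a'(r)^{\lambda+1},\,b'(r)^{\lambda+1}\big),
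\end{align}
and its diagonal entries lie between two positive constants.

\step{3}{Factorization} For $k\ge1$, let $X_k$ be the Banach space of continuous functions $\Psi:\,]-\infty,Y]\to\R^2$ with $\|\Psi\|_k\coloneqq\sup_ye^{-ky}|\Psi(y)|<\infty$. For $\mu>0$, consider the fractional integral
\[
J^\mu\Psi(y)\coloneqq\frac1{\Gamma(\mu)}\int_{-\infty}^y(y-y')^{\mu-1}\Psi(y')\dd y'.
\]
It preserves the componentwise order, and it satisfies $J^\mu e^{ky}=k^{-\mu}e^{ky}$ and $J^\mu J^{\mu'}=J^{\mu+\mu'}$. It is injective on $X_k$, because integer powers of $J^1$ are.

Fix an integer $n>\lambda+1$ and set $\beta\coloneqq n-\lambda-1>0$. By Fubini's theorem,
\[
J^\beta T\Psi(y)=\int_{-\infty}^yN(y',y-y')\,\Psi(y')\dd y',\qquad
N(y',\tau)\coloneqq\frac{\tau^{n-1}}{\Gamma(\beta)}\int_0^1(1-\sigma)^{\beta-1}\sigma^\lambda M(y',\sigma\tau)\dd\sigma.
\]
At $\tau=0$, we have $\partial_\tau^jN=0$ for $j<n-1$ and $\partial_\tau^{n-1}N=D(y')$. By \eqref{eq:M-bound}, $|\partial_\tau^jN|\le C(1+\tau)^{n-1}$ for $j\le n$. Differentiating $n$ times, we get
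\[
\partial_y^nJ^\beta T\Psi=D\Psi+K\Psi,\qquad K\Psi(y)\coloneqq\int_{-\infty}^y\partial_\tau^nN(y',y-y')\,\Psi(y')\dd y'.
\]
The derivatives of lower order vanish at $-\infty$, so $J^\beta T=J^n(D+K)$. Since $J^\beta$ is injective,
\begin{align}\label{eq:factor}
T=J^{\lambda+1}(D+K)\quad\text{on }X_k,\qquad\|K\|_{X_k\to X_k}\le C\int_0^\infty(1+\tau)^{n-1}e^{-k\tau}\dd\tau\le\frac Ck,
\end{align}
with $C$ independent of $k\ge1$.

\step{4}{Solvability} By \eqref{eq:D} and \eqref{eq:factor}, for large $k$ the operator $D+K$ is invertible on $X_k$, and its inverse is bounded independently of $k$. If $\phi$ is as in (a), then $h$ and all its derivatives belong to $X_k$, by \eqref{eq:v}. Hence $h=J^nh^{(n)}=J^{\lambda+1}J^\beta h^{(n)}$, and
\[
\Psi\coloneqq(D+K)^{-1}H,\qquad H\coloneqq J^\beta h^{(n)},
\]
solves \eqref{eq:volterra}. Since $a(s)$ and $b(s)$ are comparable to $s$, the corresponding function $\psi$ is continuous in $I$ and $|\psi(\xi)|\le C|\xi|^k$. This proves (a).

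\step{5}{Positivity} Let $\phi=r^k=e^{ky}$. In this step, the constants do not depend on $k$. By the Leibniz rule and \eqref{eq:v},
\[
h^{(n)}(y)=k^ne^{ky}\Big(\big(b'(r),a'(r)\big)+O(1/k)\Big).
\]
For large $k$, both components of $h^{(n)}$ thus lie between $C^{-1}k^ne^{ky}$ and $Ck^ne^{ky}$. As $J^\beta$ preserves the order, both components of $H$ lie between $C^{-1}k^{\lambda+1}e^{ky}$ and $Ck^{\lambda+1}e^{ky}$. In particular, $\|\Psi\|_k\le Ck^{\lambda+1}$, and so
\[
\Psi=D^{-1}H-D^{-1}K\Psi,\qquad\|D^{-1}K\Psi\|_k\le Ck^\lambda.
\]
Because $D$ is diagonal and positive, both components of $\Psi$ are at least $(C^{-1}k^{\lambda+1}-Ck^\lambda)\,e^{ky}$. Fixing $k$ large enough proves (b).
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}(i)]
Let $g_0$ be the function of Lemma \ref{lm:volterra}(b). It is convex and compatible, and $g_0''>0$ except at $v(0)$. By Proposition \ref{prop:balance}, $S\,\partial_mE^{g_0}<0$ at the points of $\Sigma\cap\{\rho>0\}$ off the equilibrium curve. By \eqref{eq:trace}, $(\eta^{g_0})''>0$ in $]0,\bar\rho]$.
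\end{proof}

\section{Proof of Theorem \ref{th:main}(ii)}\label{sec:production}

The entropy $E^{g_0}$ has two uses. Its dissipation forces the solutions toward equilibrium, and its convexity dominates that of the other compatible entropies.

\begin{proof}[Proof of Theorem \ref{th:main}(ii)] \,

\step{1}{Approach to equilibrium} Let $\mathcal K\subset\Omega$ be compact. We test \eqref{eq:balance}, for $g=g_0$, with a cutoff function equal to $1$ on $\mathcal K$. Since $E^{g_0}$ and $Q^{g_0}$ are bounded in $\Sigma$,
\begin{align}\label{eq:diss}
\iint_{\mathcal K}\big|S\,\partial_mE^{g_0}\big|(\rho_\eps,u_\eps)\,\wet\dd x\dd t\le C_{\mathcal K}\,\eps.
\end{align}
For $\delta>0$, the continuous function $|S\,\partial_mE^{g_0}|$ is positive on the compact set
\[
\Sigma_\delta\coloneqq\{(\rho,u)\in\Sigma:\ \rho\ge\delta,\ |u-V(\rho)|\ge\delta\}.
\]
Hence the set of points of $\mathcal K$ where $(\rho_\eps,u_\eps)\in\Sigma_\delta$ has measure at most $C_{\mathcal K,\delta}\,\eps$. A continuous function on $\Sigma$ that vanishes both for $\rho=0$ and for $u=V(\rho)$ is uniformly small outside $\Sigma_\delta$ when $\delta$ is small. Therefore, for every $g\in\mathrm C^2(\R)$,
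\begin{align}\label{eq:errors}
m_\eps-f(\rho_\eps),\quad E^g(\rho_\eps,u_\eps)-\eta^g(\rho_\eps),\quad Q^g(\rho_\eps,u_\eps)-q^g(\rho_\eps)\ \longrightarrow\ 0\quad\text{in }\mathrm L^2_\loc(\Omega).
\end{align}

\step{2}{Decomposition of the entropy production} Let $g$ be convex and compatible. We write $\pt\eta^g(\rho_\eps)+\px q^g(\rho_\eps)=\mathcal I_{1,\eps}+\mathcal I_{2,\eps}$, where
\begin{align*}
\mathcal I_{1,\eps}&\coloneqq\pt\big(\eta^g(\rho_\eps)-E^g(\rho_\eps,u_\eps)\big)+\px\big(q^g(\rho_\eps)-Q^g(\rho_\eps,u_\eps)\big),\\
\mathcal I_{2,\eps}&\coloneqq\pt E^g(\rho_\eps,u_\eps)+\px Q^g(\rho_\eps,u_\eps).
\end{align*}
By \eqref{eq:errors}, $\mathcal I_{1,\eps}\to0$ in $\mathrm W^{-1,2}_\loc(\Omega)$. By \eqref{eq:balance}, $\mathcal I_{2,\eps}\le0$, so Lemma \ref{lm:Murat} applies to it. Thus \eqref{eq:goal} holds for $\eta=\eta^g$. It also holds for affine $\eta$, because $\pt\rho_\eps+\px f(\rho_\eps)=\px(f(\rho_\eps)-m_\eps)$.

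\step{3}{Smooth entropies that are affine near vacuum} Let $\eta\in\mathrm C^\infty([0,\bar\rho])$, with $\eta''=0$ near $0$. The function
\[
\phi(r)\coloneqq\frac{\rho\,\eta''(\rho)}{c(\rho)^2\,(1-v'(r)^2)}
\]
is smooth and vanishes near $0$. Lemma \ref{lm:volterra} gives a compatible function $g$ with this profile, and a constant $L$ such that $|g''|\le Lg_0''$. By \eqref{eq:trace}, $\eta-\eta^g$ is affine. Moreover, $g$ is the difference of the convex compatible functions $g+Lg_0$ and $Lg_0$. By Step 2 and linearity, \eqref{eq:goal} holds for $\eta$.

\step{4}{Conclusion} Any $\eta\in\mathrm C^1([0,\bar\rho])$ is the $\mathrm C^1$-limit of entropies $\eta_j$ as in Step 3. The fluxes $q_j$, normalized by $q_j(0)=q(0)$, converge uniformly to $q$. On each bounded open set, the entropy productions of $\eta_j$ therefore converge to that of $\eta$ in $\mathrm W^{-1,2}$, uniformly in $\eps$. This proves \eqref{eq:goal} for $\eta$.
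\end{proof}

\section{Proof of Theorem \ref{th:convergence} and Theorem \ref{th:SV}}\label{sec:proof}

\begin{proof}[Proof of Theorem \ref{th:convergence}]
Suppose that $\rho_\eps\wstar\rho$ along a subsequence. By Theorem \ref{th:main}(ii) and Proposition \ref{prop:cc}, $m_\eps\wstar f(\rho)$. Passing to the limit in the mass equation, we see that $\rho$ is a weak solution of \eqref{eq:limit}. Proposition \ref{prop:cc} also gives strong convergence when $f$ is affine on no interval. This proves (i).

For (ii), we apply Proposition \ref{prop:one} with
\[
(\eta,q)=(\eta^{g_0},q^{g_0}),\qquad(E_\eps,Q_\eps)=(E^{g_0},Q^{g_0})(\rho_\eps,u_\eps),\qquad\sigma_\eps=0.
\]
Its hypotheses follow from Theorem \ref{th:main}(i), \eqref{eq:trace}, \eqref{eq:balance}, and \eqref{eq:errors}.
\end{proof}

At $F=2$, no function $g$ with $g''>0$ satisfies \eqref{eq:Em-zero}. We combine two entropies instead. The first shows that states with $u<V(\rho)$ are negligible. The second is the energy, which is dissipated at the remaining states.

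\begin{proof}[Proof of Theorem \ref{th:SV}] \,

\step{1}{The case $F<2$} Assumptions \eqref{ass:S}--\eqref{ass:sub} hold for every $\bar\rho$, with $\alpha=F/2$. A uniformly bounded family takes values in $\Sigma$ as soon as $(1-\alpha)R\ge\sup_\eps\|\rho_\eps^\theta+|u_\eps|\|_{\mathrm L^\infty}$. The flux $f=\frac F2\rho^{3/2}$ is strictly convex, so Theorem \ref{th:convergence}(ii) applies.

\step{2}{The case $F=2$: states below equilibrium} Now $\theta=\lambda=1/2$, $v(r)=r$, and $S=r^2-u|u|$. The constants below depend on the uniform bound of the family. Take $g_1(\xi)\coloneqq\xi_-^3$ and set
\[
G\coloneqq\int(u+rz)_-^2\dd\omega(z),\qquad d\coloneqq r-u.
\]
Then $\partial_mE^{g_1}=-3G$, and $G=0$ unless $d>0$. For $d>0$, we have $S\ge rd/2$. Indeed, $S=(r+u)\,d$ if $u\ge0$, while $S=r^2+u^2\ge d^2/2$ and $d\ge r$ if $u<0$. Therefore
\[
W\coloneqq-S\,\partial_mE^{g_1}\,\mathbf 1_{\{\rho>0\}}=3SG\,\mathbf 1_{\{\rho>0\}}\ge0.
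\]
Since $(u+rz)_-\le d$ when $d>0$, we also have
\[
|Q^{g_1}|\le CE^{g_1},\qquad 0\le E^{g_1}\le r^2d_+\,G\le CW.
\]
Let $W_\eps\coloneqq W(\rho_\eps,u_\eps)$. For non-negative $\varphi\in\mathrm C_c^\infty(\Omega)$, inequality \eqref{eq:admissible} gives
\[
\iint\varphi\,W_\eps\le C\eps\iint|\nabla\varphi|\,W_\eps.
\]
The functions $W_\eps$ are uniformly bounded. Iterating six times on nested compact sets, we obtain
\begin{align}\label{eq:eps6}
\iint_{\mathcal K}W_\eps\le C_{\mathcal K}\,\eps^6\qquad\text{for every compact }\mathcal K\subset\Omega.
\end{align}

\step{3}{The case $F=2$: energy} Take $g_2(\xi)\coloneqq\xi^2$, so that $S\,\partial_mE^{g_2}=2uS$. This is positive only if $0<u<r$. In that range, $uS\le Cd$, $S\ge d^2$, and
\[
G\ge\frac{d^2}{4}\,\omega\Big\{z:\ 1+z\le\frac d{2r}\Big\}\ge C^{-1}d^2\Big(\frac dr\Big)^{3/2}\ge C^{-1}d^{7/2}.
\]
Hence $(uS)_+\le CW^{2/11}$ at all states. Let $\sigma_\eps\coloneqq2\eps^{-1}(uS)_+(\rho_\eps,u_\eps)$. By \eqref{eq:eps6} and H\"older's inequality, $\iint_{\mathcal K}\sigma_\eps\le C_{\mathcal K}\,\eps^{1/11}\to0$. Inequality \eqref{eq:admissible} now reads
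\[
\pt E^{g_2}(\rho_\eps,u_\eps)+\px Q^{g_2}(\rho_\eps,u_\eps)\le\sigma_\eps-\frac2\eps\,(uS)_-(\rho_\eps,u_\eps)\,\wet.
\]
Testing it with a cutoff function and using \eqref{eq:eps6}, we find
\[
\iint_{\mathcal K}\big(W+(uS)_-\big)(\rho_\eps,u_\eps)\,\wet\le C_{\mathcal K}\,\eps.
\]
The function $W+(uS)_-$ is continuous for $\rho>0$, and positive there when $u\ne r$. So \eqref{eq:errors} follows as in Step 1 of Section \ref{sec:production}.

Finally, $\int z^2\dd\omega=1/4$ gives $\eta^{g_2}=\frac54\rho^2$ and $q^{g_2}=\frac32\rho^{5/2}$. This is a strictly convex entropy pair for $f=\rho^{3/2}$. Proposition \ref{prop:one} completes the proof of (i).

\step{4}{The case $F>2$} By \cite{Dre49} (see also \cite{JNRYZ19}), system \eqref{eq:euler} with $\eps=1$ has a periodic traveling wave $(\tilde\rho,\tilde u)(x-st)$ that is bounded and piecewise smooth, with $\tilde\rho$ positive and non-constant, and whose jumps are Lax shocks. Lax shocks of isentropic gas dynamics satisfy the entropy inequality for all convex entropies (see \cite[Chapter 8]{Daf16}). Hence
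\[
(\rho_\eps,u_\eps)(t,x)\coloneqq(\tilde\rho,\tilde u)\Big(\frac{x-st}\eps\Big)
\]
is a uniformly bounded family of admissible solutions. Both $\rho_\eps(0,\cdot)$ and $\rho_\eps$ converge weakly-$\ast$ to the mean value of $\tilde\rho$. Since $\tilde\rho$ is not constant, no subsequence of $\{\rho_\eps\}$ converges strongly.
\end{proof}

\section{Conclusions and future directions}\label{sec:conclusion}

For polytropic gas dynamics, the subcharacteristic condition produces convex entropies that the source dissipates in the whole invariant region. This removes the restriction to a neighborhood of equilibrium from the zero relaxation limit. For the Saint-Venant equations with Ch\'ezy friction, it shows that the linear threshold $F=2$ is also the threshold for the kinematic wave approximation of large solutions.

Several questions are not settled here. If $f$ has inflection points, we prove that the limits are weak solutions, but not that they satisfy all of Kruzhkov's inequalities: the entropies in Step 3 of Section \ref{sec:production} extend only to \emph{differences} of convex entropies. For friction laws that are unbounded near dry states, such as Manning's, our theorems apply to any admissible solutions in $\Sigma$, but Remark \ref{rk:existence} does not provide them. We also give no rate of convergence.

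Lemma \ref{lm:volterra} uses little more than the behavior of the entropy kernel at the two ends of its support. It would be interesting to extend it to general pressure laws and to other $2\times2$ systems with convex invariant regions.

\begin{thebibliography}{JNRYZ19}

\bibitem[AG01]{AG01} D.~Amadori and G.~Guerra, \emph{Global BV solutions and relaxation limit for a system of conservation laws}, Proc. Roy. Soc. Edinburgh Sect. A 131 (2001), 1--26.

\bibitem[BS20]{BS20} A.~Bressan and W.~Shen, \emph{On traffic flow with nonlocal flux: a relaxation representation}, Arch. Ration. Mech. Anal. 237 (2020), 1213--1236.

\bibitem[CLL94]{CLL94} G.-Q.~Chen, C.~D.~Levermore, and T.-P.~Liu, \emph{Hyperbolic conservation laws with stiff relaxation terms and entropy}, Comm. Pure Appl. Math. 47 (1994), 787--830.

\bibitem[CL93]{CL93} G.-Q.~Chen and T.-P.~Liu, \emph{Zero relaxation and dissipation limits for hyperbolic conservation laws}, Comm. Pure Appl. Math. 46 (1993), 755--781.

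\bibitem[CL89]{CL89} G.-Q.~Chen and Y.-G.~Lu, \emph{The study on application way of the compensated compactness theory}, Chinese Sci. Bull. 34 (1989), 15--19.

\bibitem[CCS77]{CCS77} K.~N.~Chueh, C.~C.~Conley, and J.~A.~Smoller, \emph{Positively invariant regions for systems of nonlinear diffusion equations}, Indiana Univ. Math. J. 26 (1977), 373--392.

\bibitem[CDH25]{CDH25} G.~M.~Coclite, N.~De~Nitti, and K.~Huang, \emph{Singular limit for a class of nonlocal conservation laws via compensated compactness}, arXiv:2511.15631 (2025).

\bibitem[Daf16]{Daf16} C.~M.~Dafermos, \emph{Hyperbolic Conservation Laws in Continuum Physics}, 4th ed., Springer, 2016.

\bibitem[DOW04]{DOW04} C.~De~Lellis, F.~Otto, and M.~Westdickenberg, \emph{Minimal entropy conditions for Burgers equation}, Quart. Appl. Math. 62 (2004), 687--700.

\bibitem[DiP83]{DiP83} R.~J.~DiPerna, \emph{Convergence of the viscosity method for isentropic gas dynamics}, Comm. Math. Phys. 91 (1983), 1--30.

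\bibitem[Dre49]{Dre49} R.~F.~Dressler, \emph{Mathematical solution of the problem of roll-waves in inclined open channels}, Comm. Pure Appl. Math. 2 (1949), 149--194.

\bibitem[GL19]{GL19} P.~Goatin and N.~Laurent-Brouty, \emph{The zero relaxation limit for the Aw--Rascle--Zhang traffic flow model}, Z. Angew. Math. Phys. 70 (2019).

\bibitem[HPW11]{HPW11} F.~Huang, R.~Pan, and Z.~Wang, \emph{$L^1$ convergence to the Barenblatt solution for compressible Euler equations with damping}, Arch. Ration. Mech. Anal. 200 (2011), 665--689.

\bibitem[Ish84]{Ish84} H.~Ishii, \emph{Uniqueness of unbounded viscosity solution of Hamilton--Jacobi equations}, Indiana Univ. Math. J. 33 (1984), 721--748.

\bibitem[Jef25]{Jef25} H.~Jeffreys, \emph{The flow of water in an inclined channel of rectangular section}, Philos. Mag. 49 (1925), 793--807.

\bibitem[JNRYZ19]{JNRYZ19} M.~A.~Johnson, P.~Noble, L.~M.~Rodrigues, Z.~Yang, and K.~Zumbrun, \emph{Spectral stability of inviscid roll waves}, Comm. Math. Phys. 367 (2019), 265--316.

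\bibitem[KR02]{KR02} K.~H.~Karlsen and N.~H.~Risebro, \emph{A note on front tracking and the equivalence between viscosity solutions of Hamilton--Jacobi equations and entropy solutions of scalar conservation laws}, Nonlinear Anal. 50 (2002), 455--469.

\bibitem[Kru70]{Kru70} S.~N.~Kruzhkov, \emph{First order quasilinear equations in several independent variables}, Math. USSR-Sb. 10 (1970), 217--243.

\bibitem[LM97]{LM97} C.~Lattanzio and P.~Marcati, \emph{The zero relaxation limit for the hydrodynamic Whitham traffic flow model}, J. Differential Equations 141 (1997), 150--178.

\bibitem[LM99]{LM99} C.~Lattanzio and P.~Marcati, \emph{The zero relaxation limit for $2\times2$ hyperbolic systems}, Nonlinear Anal. 38 (1999), 375--389.

\bibitem[Lax71]{Lax71} P.~D.~Lax, \emph{Shock waves and entropy}, in: Contributions to Nonlinear Functional Analysis, Academic Press, 1971, 603--634.

\bibitem[LW55]{LW55} M.~J.~Lighthill and G.~B.~Whitham, \emph{On kinematic waves. I. Flood movement in long rivers}, Proc. Roy. Soc. London Ser. A 229 (1955), 281--316.

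\bibitem[LPS96]{LPS96} P.-L.~Lions, B.~Perthame, and P.~E.~Souganidis, \emph{Existence and stability of entropy solutions for the hyperbolic systems of isentropic gas dynamics in Eulerian and Lagrangian coordinates}, Comm. Pure Appl. Math. 49 (1996), 599--638.

\bibitem[LPT94]{LPT94} P.-L.~Lions, B.~Perthame, and E.~Tadmor, \emph{Kinetic formulation of the isentropic gas dynamics and $p$-systems}, Comm. Math. Phys. 163 (1994), 415--431.

\bibitem[Liu87]{Liu87} T.-P.~Liu, \emph{Hyperbolic conservation laws with relaxation}, Comm. Math. Phys. 108 (1987), 153--175.

\bibitem[LNY00]{LNY00} T.~Luo, R.~Natalini, and T.~Yang, \emph{Global BV solutions to a $p$-system with relaxation}, J. Differential Equations 162 (2000), 174--198.

\bibitem[Mur81]{Mur81} F.~Murat, \emph{L'injection du c\^one positif de $H^{-1}$ dans $W^{-1,q}$ est compacte pour tout $q<2$}, J. Math. Pures Appl. 60 (1981), 309--322.

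\bibitem[Nat96]{Nat96} R.~Natalini, \emph{Convergence to equilibrium for the relaxation approximations of conservation laws}, Comm. Pure Appl. Math. 49 (1996), 795--823.

\bibitem[Pan94]{Pan94} E.~Yu.~Panov, \emph{Uniqueness of the solution of the Cauchy problem for a first order quasilinear equation with one admissible strictly convex entropy}, Math. Notes 55 (1994), 517--525.

\bibitem[Ser00]{Ser00} D.~Serre, \emph{Relaxations semi-lin\'eaire et cin\'etique des syst\`emes de lois de conservation}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 17 (2000), 169--192.

\bibitem[Tar79]{Tar79} L.~Tartar, \emph{Compensated compactness and applications to partial differential equations}, in: Nonlinear Analysis and Mechanics: Heriot-Watt Symposium, Vol.~IV, Pitman, 1979, 136--212.

\bibitem[Whi74]{Whi74} G.~B.~Whitham, \emph{Linear and Nonlinear Waves}, Wiley, 1974.

\bibitem[YZ20]{YZ20} Z.~Yang and K.~Zumbrun, \emph{Stability of hydraulic shock profiles}, Arch. Ration. Mech. Anal. 235 (2020), 195--285.

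\bibitem[Yon99]{Yon99} W.-A.~Yong, \emph{Singular perturbations of first-order hyperbolic systems with stiff source terms}, J. Differential Equations 155 (1999), 89--132.

\end{thebibliography}

\end{document}
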